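\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{subsection}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\D}{\mathbb D}
\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\tilde{\mathfrak g}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\e}{\mathsf e}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\wt}{wt}
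\DeclareMathOperator{\qch}{qch}
\DeclareMathOperator{\gch}{gch}
\DeclareMathOperator{\grk}{grk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Characters at roots of unity]{Irreducible Characters and Jantzen Filtrations for\\ Quantum Affine Algebras at Roots of Unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small
\begin{minipage}{360pt}
{\bf Abstract:} We determine the q-characters of all finite-dimensional simple modules for Lusztig's specialization of an untwisted quantum affine algebra at a root of unity. They are given by the Kazhdan--Lusztig type algorithm of Nakajima and Hernandez. This proves the root of unity conjecture of Hernandez, which was known in simply laced types. There is no restriction on the type or on the order of the root of unity. We also prove that the coefficients of the polynomials produced by the algorithm are the composition multiplicities of the Jantzen layers of the Weyl modules.
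\end{minipage}}

\section*{Introduction}

Let $\g$ be a complex simple Lie algebra and $U_q(\tg)$ its quantum loop algebra. Lusztig's integral form of $U_q(\tg)$ can be specialized at any $\xi\in\C^\times$. When $\xi$ is a root of unity, the finite-dimensional simple modules $V_\xi(m)$ of the resulting algebra $U_\xi(\tg)$ were classified by Chari and Pressley \cite{CP} and by Frenkel and Mukhin \cite{FM2}. The main problem left open by the classification is to find their q-characters, or even their dimensions. We solve this problem for every $\g$ and every root of unity.

For simply laced $\g$ the solution is due to Nakajima \cite{N1}. He used quiver varieties to attach a $t$-analogue of the q-character to each standard module, and showed that a Kazhdan--Lusztig type algorithm extracts the irreducible characters from these. Hernandez constructed the $t$-analogues algebraically for all $\g$. He conjectured that the algorithm remains valid, first for $\xi$ of infinite order \cite[Conjecture 7.3]{H1} and then for roots of unity \cite[Conjecture 6.6]{H2}. The first conjecture was proved in type $B$ in \cite{FHOO} and in all classical types in \cite{FQ}, and Negu\c t \cite{Ne} reduced it in general to a purity statement. As far as we know, the second has been open in every non simply laced type. Jakeli\'c and Moura \cite{JM} point out this gap. They also show that, at a root of unity, a Weyl module need not be a tensor product of fundamental modules and a fundamental Weyl module need not be simple. Thus two basic tools of the generic theory are lost.

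Our main result, Theorem \ref{t:main}, establishes the root of unity conjecture. Even orders, small orders and orders divisible by the lacing number are all allowed. We prove moreover that the polynomials of the algorithm record the multiplicities in the layers of the Jantzen filtration of the Weyl module $W_\xi(m)$. In particular, their coefficients are nonnegative. The proof treats all $\xi\in\C^\times$ together, so that infinite order is included.

We work with smooth moduli spaces of framed representations of the quiver of Hernandez and Leclerc \cite{HL}. At a root of unity this quiver acquires oriented cycles of a single color. They account for the divided powers, and the nilpotent locus is then too small to describe the Weyl module. We replace it by the attracting set of the torus action which corresponds to moving $q$ away from $\xi$. The integral form of the Weyl module is easily seen to lie in the lattice of attracting classes. We prove that the two lattices are equal (Theorem \ref{t:lattice}) by adding up their discriminants over \emph{all} values of $\xi$ and comparing the total with a bound coming from global bases. Next, a potential is used to confine certain vanishing cycles to the repelling set. The relative hard Lefschetz theorem then determines the position of the lattice inside its dual (Proposition \ref{p:lefschetz}). Finally, a factorization of the direct image of the constant sheaf (Proposition \ref{p:dec}) allows us to compare Weyl modules with different highest $\ell$-weights.

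Several ideas are borrowed. The residue formula for the contravariant form, and the use of orders of vanishing of shuffle elements to define $t$-characters, are due to Negu\c t for $\xi$ of infinite order \cite{Ne}. The potential is that of \cite{GLS,HL}. Varagnolo and Vasserot \cite{VV} used it on the same moduli spaces to construct representations in critical K-theory; we do not need their construction. The duality between attracting and repelling cycles is familiar from \cite{MO}. The derivation of Jantzen filtrations from hard Lefschetz follows the pattern of \cite[\S14]{BL}, which was applied to simply laced quantum affine algebras in \cite{FH,Gr}. Proposition \ref{p:dec} is modeled on the treatment of symmetric quivers in \cite{MR}.

Section \ref{s:weyl} reviews Weyl modules, bounds their discriminants, and states the main theorem. Section \ref{s:geom} contains the geometry, for an arbitrary quiver. In Section \ref{s:grading} we grade the Weyl modules and compute their graded characters. Section \ref{s:proof} completes the proof and gives an example in type $G_2$.

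\section{Weyl Modules and $t$-Analogues of Characters}\label{s:weyl}

\subsection{Notation and restricted specialization}
Set $\N=\Z_{\ge0}$ and $\A=\C[q,q^{-1}]$. Let $(c_{ij})_{i,j\in I}$ be the Cartan matrix of $\g$, where $I$ is a set of integers. Let $d_i$ be the coprime positive integers for which $b_{ij}=d_ic_{ij}$ is symmetric, and put $q_i=q^{d_i}$ and $r^\vee=\max d_i$. The simple roots $\alpha_i$ satisfy $(\alpha_i,\alpha_j)=b_{ij}$, and the fundamental weights are denoted by $\omega_i$.

The $\C(q)$-algebra $U_q(\tg)$ is generated by the coefficients of the Drinfeld currents $x_i^\pm(z)=\sum_r x^\pm_{i,r}z^{-r}$ and $\psi_i^\pm(z)=\sum_{\pm r\ge0}\psi^\pm_{i,r}z^{-r}$; see \cite[\S1.2]{JM}. The relations we use explicitly are
\begin{equation}\label{e:rel}
\psi_i^\pm(z)x_j^-(z')=\frac{z-q^{b_{ij}}z'}{q^{b_{ij}}z-z'}\,x_j^-(z')\psi_i^\pm(z),\qquad
[x^+_{i,r},x^-_{j,s}]=\delta_{ij}\frac{\psi^+_{i,r+s}-\psi^-_{i,r+s}}{q_i-q_i^{-1}}.
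\end{equation}
Let $\dagger$ be the anti-involution which exchanges $x^+_{i,r}$ with $x^-_{i,r}$ and fixes the $\psi_i^\pm(z)$. Lusztig's form $U_\A$ is stable under $\dagger$ and contains the divided powers of the Chevalley generators. It has a triangular decomposition $U_\A^-U_\A^0U_\A^+$, where $U_\A^\pm$ is generated by the divided powers of the $x^\pm_{i,r}$ \cite{CP,FM2}. For $\xi\in\C^\times$, put $U_\xi(\tg)=U_\A/(q-\xi)U_\A$. All modules are of type 1.

We write $\ell$-weights as Laurent monomials in variables $Y_{i,a}$, where $i\in I$ and $a\in\C^\times$. The finite-dimensional simple modules $V_\xi(m)$ are indexed by the dominant monomials $m$, that is, those without negative exponents. Their q-characters $\qch V_\xi(m)$ are linearly independent \cite{CP,FM2}. Set
$$A_{i,a}=Y_{i,a\xi^{d_i}}Y_{i,a\xi^{-d_i}}\prod_{j\ne i}\ \prod_{k=0}^{-c_{ji}-1}Y^{-1}_{j,a\xi^{c_{ji}+1+2k}}.$$
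For a finitely supported function $v:I\times\C^\times\to\N$, put $A^{-v}=\prod A_{i,a}^{-v(i,a)}$. We write $m'<m$ if $m'=mA^{-v}$ for some $v\ne0$.

\subsection{Weyl modules and the Jantzen filtration}\label{ss:weyl}
Let $m=\prod Y_{i,a}^{m_{i,a}}$ be dominant. Put $\lambda_a=\sum_im_{i,a}\omega_i$ and $\lambda=\sum_a\lambda_a$. Let $V_q(m)$ be the simple $U_q(\tg)$-module with a highest-$\ell$-weight vector $\one$ on which $\psi_i^\pm(z)$ acts by the expansions of
$$\Psi_i(z)=\prod_a\Big(\frac{q_iz-a}{z-q_ia}\Big)^{m_{i,a}}.$$
The parameters $a$ do not depend on $q$. Hence, by right negativity \cite{FM1}, $m$ is the only dominant monomial in the q-character of the corresponding tensor product of fundamental modules, and this tensor product is $V_q(m)$.

The submodule $\W=U_\A\one=U_\A^-\one$ is an $\A$-lattice in $V_q(m)$ \cite{FM2}. Put $W_\xi(m)=\W/(q-\xi)\W$. This module has simple quotient $V_\xi(m)$, and its q-character is obtained from that of $V_q(m)$ by setting $q=\xi$. It is the Weyl module of \cite{JM}, though we shall not use its universal property.

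There is a unique symmetric bilinear form on $V_q(m)$ with $\langle\one,\one\rangle=1$ and $\langle Gx,x'\rangle=\langle x,G^\dagger x'\rangle$. It is nondegenerate and takes values in $\A$ on $\W$. The \emph{Jantzen filtration} consists of the submodules
$$W_\xi(m)^j=\text{image of }\{x\in\W:\langle x,\W\rangle\subseteq(q-\xi)^j\A\},\qquad j\ge0.$$
Its top layer is $V_\xi(m)$. Let $D_\mu\in\A$ be the Gram determinant of the weight space $\W_\mu$, which is defined up to a unit.

\subsection{A bound for the Gram determinant}
In this subsection $e_i,f_i,k_i$, for $i\in I\sqcup\{0\}$, are the Chevalley generators. The bar involution is $\C$-linear, fixes $e_i$ and $f_i$, and inverts $q$ and $k_i$. Let $W(\varpi_i)_a$ be Kashiwara's fundamental module with spectral parameter $a$. We need the following known facts.

\begin{thm}\label{t:global}
Let $V=\bigotimes_sW(\varpi_{i_s})_{a_s}$ and $V'=\bigotimes_sW(\varpi_{i_s})_{1/a_s}$ with $a_s\in\C^\times$. Let $\one$ and $\one'$ be their top vectors, of weight $\lambda$.
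\begin{enumerate}
\item $V$ has a bar involution which fixes $\one$ and is compatible with that of $U_q(\tg)$.
\item There is a pairing of $V'$ with $V$ such that $(\one',\one)=1$ and the adjoints of $e_i$ and $f_i$ are $q_i^{-1}k_i^{-1}f_i$ and $q_i^{-1}k_ie_i$.
\item Let $r=\dim V_\mu$. There are bar-invariant $\A$-linear combinations $G_1,\dots,G_r$ of monomials of weight $\mu-\lambda$ in the divided powers of the $e_i$ and $f_i$, such that $(G_j\one',G_k\one)\in\delta_{jk}+q\C[q]$.\hfill\qedsymbol
\end{enumerate}
\end{thm}

Part (a) is in \cite[\S8]{Ka}. The pairing in (b) is the product of the polarizations of the factors, for which the crystal basis is orthonormal at $q=0$ \cite[Theorem 2.20 and Remark 2.21]{BN}. The crystal of $V$ is connected \cite{AK}. By \cite[Theorem 4.16]{BN}, each of its elements is therefore represented by a global basis vector of the extremal weight module. This gives (c).

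\begin{prop}\label{p:bound}
We have $\sum_{\xi\in\C^\times}\ord_{q=\xi}D_\mu\le\big((\lambda,\lambda)-(\mu,\mu)\big)\dim V_q(m)_\mu$.
\end{prop}

\begin{proof}
The Drinfeld polynomial of $W(\varpi_i)_1$ has the root $\pm q^n$, with $n$ independent of $i$ (see \cite[\S\S2--3]{N2}; the computation applies to all untwisted types). The automorphism $x^\pm_{i,r}\mapsto q^{nr}x^\pm_{i,r}$ preserves $U_\A$ and commutes with $\dagger$. So we may replace $V_q(m)$ by a module $V$ as in Theorem \ref{t:global}.

Let $\omega$ be the anti-involution which exchanges $e_i$ and $f_i$, and define $g_{jk}\in\A$ by $\omega(G_j)G_k\one=g_{jk}\one$. By (a), $g_{jk}$ is bar-invariant. On a step from weight $\mu'$ to weight $\mu''$, the adjoints in (b) differ from $\omega(e_i)$ and $\omega(f_i)$ by the factor $q^{((\mu'',\mu'')-(\mu',\mu'))/2}$. Hence $q^\kappa g_{jk}\in\delta_{jk}+q\C[q]$, where $2\kappa=(\lambda,\lambda)-(\mu,\mu)$. It follows that $\det(g_{jk})$ has exactly $2\kappa r$ zeros in $\C^\times$, counted with multiplicity. Finally, $g_{jk}=\langle\omega(G_j)^\dagger\one,G_k\one\rangle$ and both vectors lie in $\W_\mu$. Thus $D_\mu$ divides $\det(g_{jk})$.
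\end{proof}

\subsection{The algorithm and the main theorem}\label{ss:alg}
We first recall the generic $t$-analogues from \cite{H1}; see also \cite[\S2]{FQ}. Write $Y_{i,k}$ and $A_{i,k}$, with $k\in\Z$, for the variables with spectral parameter $q^k$. The Laurent monomials in the $Y_{i,k}$ form a bar-invariant basis of a quantum torus over $\Z[t^{\pm1/2}]$. Let $\mathfrak K_i$ be the subalgebra generated by the $Y_{i,k}(1+A^{-1}_{i,k+d_i})$ and the $Y_{j,k}^{\pm1}$ with $j\ne i$.

\begin{thm}[{\cite[Theorem 5.11]{H1}}]\label{t:F}
For each dominant monomial $m$ there is a unique element $F_t(m)\in\bigcap_i\mathfrak K_i$ in which $m$ has coefficient $1$ and no other dominant monomial occurs.\hfill\qedsymbol
\end{thm}

For a dominant weight $\lambda=\sum n_i\omega_i$ and a finitely supported $\nu:I\times\Z\to\N$, let $f_{\lambda,\nu}(t)$ be the coefficient of $\prod Y_{i,0}^{n_i}\prod A_{i,k}^{-\nu(i,k)}$ in $F_t(\prod Y_{i,0}^{n_i})$. These coefficients are computed by the $t$-deformed Frenkel--Mukhin algorithm of \cite{H1}.

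\begin{defn}\label{d:quiver}
The quiver $\Gamma_\xi$ has vertex set $I\times\C^\times$, and $i$ is called the color of $(i,a)$. Whenever $c_{ij}\ne0$, including the case $i=j$, there is an arrow $(j,a)\to(i,a\xi^{-b_{ij}})$ of weight $b_{ij}$. Given a Laurent monomial $m$, the quiver $\Gamma_\xi(m)$ has an extra vertex $\infty$. For each factor $Y_{i,a}^{\pm1}$ of $m$, it has two extra arrows $\infty\to(i,a\xi^{\pm d_i})$ and $(i,a\xi^{\mp d_i})\to\infty$, both of weight $-d_i$.
\end{defn}

Let $m$ be dominant. A \emph{configuration} is a finite multiset $\nu$ of triples $(i,a,k)\in I\times\C^\times\times\Z$. We think of $(i,a,k)$ as a particle of height $k$ at the vertex $(i,a\xi^k)$, and we always add one particle of height $0$ at $\infty$. Let $\bar\nu$ count the particles at each vertex of $\Gamma_\xi$, let $\nu_a$ be the part of $\nu$ with middle entry $a$, and put $f_\nu=\prod_af_{\lambda_a,\nu_a}$. Define
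\begin{equation}\label{e:sigma}
\sigma_\xi(\nu)=-\sum\sgn\big(k'-k+\wt\rho\big),\qquad \sgn 0=0.
\end{equation}
The sum runs over all ordered pairs of particles, possibly equal, of heights $k$ and $k'$, and over all arrows $\rho$ of $\Gamma_\xi(m)$ from the vertex of the first to the vertex of the second. The $t$-analogue of the q-character of $W_\xi(m)$ is
\begin{equation}\label{e:E}
E_t(m)=m\sum_\nu f_\nu(t)\,t^{\sigma_\xi(\nu)}A^{-\bar\nu}.
\end{equation}

\begin{rem}
Formula \eqref{e:E} is Hernandez's standard character, with $t$ replaced by $t^{-1}$. To see this, let $\xi$ have order $s>2r^\vee$ and let all parameters of $m$ be powers $\xi^p$ with $0\le p<s$. In \cite{H2} one lifts $m$ to the variables $Y_{i,p}$ and multiplies the $F_t(Y_{i,p})$ in increasing order of $p$. One then applies a linear map $\tau_{s,t}$, which reduces positions modulo $s$ in products of letters $Y$, $A^{-1}$ written in decreasing order of position. In both quantum tori involved, the commutation exponent of two letters is twice the signed number of arrows between them, a letter $Y$ playing the role of $\infty$.

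The particle $(i,\xi^p,k)$ is the letter $A^{-1}_{i,p+k}$. In a term of \eqref{e:sigma}, put $n=k'-k+\wt\rho$. Then $n+p'-p$ is divisible by $s$. If it is zero, then $\sgn n=\sgn(p-p')$, and these terms give the ordered product. Otherwise $\sgn n=\sgn(p'+k'-p-k)$, because $|p'-p|<s$ and $|\wt\rho|<s$. These terms give $\tau_{s,t}$. If $\xi$ has infinite order, only terms of the first kind occur, and \eqref{e:E} is the normalized ordered product of \cite{H1}. Formula \eqref{e:E} makes sense for every $\xi$.
\end{rem}

\begin{thm}\label{t:main}
Let $\g$ be any simple Lie algebra and $\xi\in\C^\times$. There are unique elements $L_t(m)\in\Z[t^{\pm1}][Y_{i,a}^{\pm1}]$, invariant under $t\mapsto t^{-1}$, and unique polynomials $P_{m,m'}\in t\Z[t]$ such that
\begin{equation}\label{e:KL}
E_t(m)=L_t(m)+\sum_{m'<m}P_{m,m'}(t)L_t(m')
\end{equation}
for all dominant $m$, where the sum is finite and $m'$ is dominant. Moreover:
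\begin{enumerate}
\item $L_t(m)$ has coefficients in $\N[t^{\pm1}]$, and its value at $t=1$ is $\qch V_\xi(m)$.
\item $P_{m,m'}(t)=\sum_j\,[W_\xi(m)^j/W_\xi(m)^{j+1}:V_\xi(m')]\,t^j$.
\end{enumerate}
\end{thm}

Uniqueness follows by induction on the weight of $m$, since no nonzero element of $t\Z[t]$ is invariant under $t\mapsto t^{-1}$. Solving \eqref{e:KL} recursively is the algorithm of \cite{H2,N1}. The remaining assertions are proved in \S\ref{ss:end}.

\section{Framed Quiver Moduli and Their Lattices}\label{s:geom}

\subsection{The moduli spaces}
In this section $\Gamma$ is any locally finite quiver, with loops allowed. Its Euler form is $\chi(v,w)=\sum_xv_xw_x-\sum_{x\to x'}v_xw_{x'}$. A \emph{framing} is a pair $u=(u^+,u^-)$ of dimension vectors. It adds a vertex $\infty$, together with $u_x^+$ arrows $\infty\to x$ and $u^-_x$ arrows $x\to\infty$. Every arrow carries an integer weight. A framed representation has the space $\C$ at $\infty$.

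Let $X_v=X_v(u)$ be the moduli space of framed representations of dimension vector $v$ which are generated at $\infty$. It is smooth of dimension $(u^++u^-)\cdot v-\chi(v,v)$, or empty. Semisimplification is a projective morphism $\pi$ from $X_v$ to the affine quotient $Z_v=Z_v(u)$ \cite{Ki}. The functions on $Z_v$ are generated by the traces of oriented cycles \cite{LP}. Scaling all arrows simultaneously contracts $Z_v$ to a point $0$.

Let $T=\C^\times$ act by scaling each arrow according to its weight. Put
$$Z_v^\pm=\{z\in Z_v:\lim_{\tau\to0}\tau^{\pm1}z=0\},\qquad X_v^\pm=\pi^{-1}(Z_v^\pm),\qquad X_v^0=\pi^{-1}(0).$$
These subsets are closed. Cohomology has complex coefficients, and $R=H_T(\mathrm{pt})=\C[\hbar]$ with $\deg\hbar=2$. Set $\cK_v=\cK_v(u)=\pi_*\C[\dim X_v]$. We grade $H_T(X_v)$ as $H_T(\cK_v)$, so the middle degree is $0$. We use freely the decomposition and relative hard Lefschetz theorems \cite{BBD,Sa} and their equivariant versions \cite{BL}. By a \emph{summand} we mean a direct summand of a shift of some $\cK_v(u)$.

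Let $y_a$ be the Chern roots of the tautological bundles on $X_v$, with $y_a$ attached to the vertex $x_a$. Define
\begin{gather*}
\eta(y_a,y_b)=\frac{\prod_{\rho:x_a\to x_b}(y_b-y_a+\hbar\wt\rho)}{(y_b-y_a)^{\delta_{x_a,x_b}}},\qquad
\e_v^0=\prod_a\prod_{\rho:x_a\to x_a}\hbar\wt\rho,\\
\e_v^+=\prod_a\prod_{\rho:\infty\to x_a}(y_a+\hbar\wt\rho),\qquad
\e_v^-=\prod_a\prod_{\rho:x_a\to\infty}(-y_a+\hbar\wt\rho).
\end{gather*}
Write $v$ as an ordered sum of blocks $v^1,\dots,v^n$. Let $\mathrm{Fl}$ parametrize the $M\in X_v$ with a chain of subrepresentations $M\supset M_1\supset\dots\supset M_{n+1}=0$, where $M_1$ vanishes at $\infty$ and $M_k/M_{k+1}$ has dimension vector $v^k$. It is cut out transversally in a flag bundle over $X_v$. So a polynomial $g$ which is symmetric in each block pushes forward from $\mathrm{Fl}$ to
\begin{equation}\label{e:push}
\e_v^-\,\Sym\Big(g\prod_{a\prec b}\eta(y_b,y_a)\Big)\in H_T(X_v).
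\end{equation}
Here $\Sym$ is the sum over shuffles, and $a\prec b$ means that the block of $a$ precedes that of $b$.

Suppose all blocks are one-dimensional. Let $\mathrm{Fl}^0\subseteq\mathrm{Fl}$ be the locus where the loops vanish on the subquotients. Its class is $\e_v^0$. It is a tower of projective bundles: given $\bar M=M/M_k$, the next step is the choice of a quotient line of the kernel of the surjection $\bigoplus_{x\to x_k}\bar M_x\to\bar M_{x_k}$. Therefore
\begin{equation}\label{e:tower}
\int_{\mathrm{Fl}^0}g=\Res_{y_1}\cdots\Res_{y_n}\frac{g}{\e_v^+\prod_{a<b}\eta(y_a,y_b)},
\end{equation}
where $\Res$ is the sum of all finite residues.

\begin{lem}\label{l:nil}
The $R$-module $H^T_*(X_v^0)$ is free and dual to $H_T(X_v)$. It is spanned by pushforwards of polynomials in the $y_a$ from the varieties $\mathrm{Fl}^0$. In particular, $H_*(X_v^0)$ is spanned by algebraic cycles.
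\end{lem}

\begin{proof}
The contraction gives $H^*(X_v)\cong H^*(X_v^0)$. This space is pure, because $X_v$ is smooth and $X_v^0$ is projective. The smooth projective varieties $\mathrm{Fl}^0$ cover $X_v^0$, so their homology surjects onto $H_*(X_v^0)$ by \cite[Proposition 8.2.5]{De}. In particular the latter is even, and the equivariant statements follow.
\end{proof}

\subsection{Attracting lattices}
The fixed locus $X_v^T$ is a disjoint union of varieties $X_\nu$. Here $\nu$ is a dimension vector lying over $v$ for the covering quiver, which has vertices $(x,k)$ with $k\in\Z$, arrows $(x,k)\to(x',k-\wt\rho)$, and the vertex $\infty$ at height $0$. The variety $X_\nu$ is the framed moduli space of this covering quiver.

View $\nu$ as a multiset of particles and define $\sigma(\nu)$ by \eqref{e:sigma}. The tangent weights along $X_\nu$ are the numbers $k'-k+\wt\rho$, with the weights $k'-k$ of the gauge group removed. The latter are symmetric about $0$. Hence $\sigma(\nu)$ is the number of negative tangent weights minus the number of positive ones.

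Let $h_\nu(t)$ be the graded dimension of the image of $H_*(X_\nu^0)\to H^*(X_\nu)$, again with middle degree $0$. The intersection form is nondegenerate on this image, so $h_\nu(t)=h_\nu(t^{-1})$.

For a summand $\cP$ on $Z_v$, define
$$N^\pm(\cP)=\text{image of }H_{Z_v^\pm,T}(\cP)\to H_T(\cP),\qquad N_v^\pm=N^\pm(\cK_v),$$
where the first subscript indicates supports. The only fixed point of $Z_v^\pm$ is $0$. By localization, both $N^\pm(\cP)$ are graded $R$-lattices in the image $N(\cP)$ of $H_{\{0\},T}(\cP)[\hbar^{-1}]$ in $H_T(\cP)[\hbar^{-1}]$. Verdier duality $\D$ gives a nondegenerate pairing $(\ ,\ )$ of degree zero between $N(\cP)$ and $N(\D\cP)$. For $\cP=\cK_v$ it is the localized integral over $X_v$. We write $\grk$ for graded rank.

\begin{prop}\label{p:attr}
The lattices $N^+(\cP)$ and $N^-(\D\cP)$ are dual to each other. Moreover,
$$\grk N_v^+=\sum_\nu h_\nu(t)\,t^{\sigma(\nu)},$$
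and the Gram determinant of $N_v^+$ has order $\sum_\nu h_\nu(1)\sigma(\nu)$ in $\hbar$.
\end{prop}

\begin{proof}
By additivity we may take $\cP=\cK_v$. Localization shows that both lattices have rank $\sum h_\nu(1)$. They pair into $R$, since $X_v^+\cap X_v^-=X_v^0$ is compact.

Choose an equivariant embedding $X_v\subseteq Z_v\times\mathbb P(E)$, and let $c(\nu)$ be the weight of $E$ corresponding to $X_\nu$. The points of $X_v^+$ whose limit has weight at least $c$ form a closed set. So do the points of $X_v^-$ whose limit has weight at most $c'$. These two sets are disjoint if $c>c'$, and they meet only in fixed points if $c=c'$. The attracting and repelling sets of $X_\nu$ are affine bundles which meet transversally along $X_\nu$. Their restrictions to the $X_\nu^0$ stratify $X_v^\pm$.

For an algebraic cycle $\gamma$ on $X_\nu^0$, let $\gamma^\pm\in N_v^\pm$ be the classes of the closures of its preimages in these two bundles. Then $\deg\gamma^\pm=\deg\gamma\pm\sigma(\nu)$. Let $\delta$ be a cycle on $X^0_{\nu'}$. By the previous paragraph, $(\gamma^+,\delta^-)$ vanishes if $c(\nu)\ge c(\nu')$ and $\nu\ne\nu'$. If $\nu=\nu'$, it is the intersection number of $\gamma$ and $\delta$ in $X_\nu$.

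By Lemma \ref{l:nil}, we can choose cycles which give bases of the spaces defining the $h_\nu$. We obtain families in $N_v^+$ and $N_v^-$ of the right cardinality whose pairing matrix is invertible over $R$. Hence these families are bases and the lattices are dual. The order of the Gram determinant is the sum of the degrees of a homogeneous basis, and the last assertion follows from the symmetry of $h_\nu$.
\end{proof}

The stratification also shows that $H_{Z_v^\pm,T}(\cP)$ is free over $R$.

\subsection{Vanishing cycles and hard Lefschetz}
For a function $\Theta$, let $\phi_\Theta$ be the vanishing cycle functor, normalized to preserve perverse sheaves. It commutes with proper direct images, smooth inverse images and duality. If $\iota$ is the inclusion of $\Theta^{-1}(0)$, the natural map $\iota^!\to\iota^*$ factors through $\phi_\Theta$ \cite[\S8.6]{KS}.

\begin{prop}\label{p:lefschetz}
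Let $\cP$ be a perverse summand on $Z=Z_v$. Let $\Theta$ be a $T$-invariant function with $\Theta(0)=0$, and suppose that $\phi_\Theta\cP$ is supported in $Z^-$. Then $N^+(\cP)$ has a homogeneous basis $(n_k)$, of degrees $j_k\ge0$, such that $(\hbar^{-j_k}n_k)$ is a basis of $N^-(\cP)$. If $\phi_\Theta\cP$ is supported in $\{0\}$, then all $j_k$ are zero.
\end{prop}

\begin{proof}
Write $N^\pm=N^\pm(\cP)$. Let $Z'$ be the closed set of points which have a limit as $\tau\to0$, and put $U=Z\setminus Z'$. The map $p:U/T\to Z/\!/T$ is projective, with $p^{-1}(0)=(Z^-\setminus0)/T$. The stabilizers in $U$ lie in a finite subgroup $T_0$, and $T/T_0$ acts freely on $U/T_0$. The $T_0$-invariant part of the direct image of $\cP$ on $U/T_0$ descends to $\bar\cP[1]$, where $\bar\cP$ is a semisimple perverse sheaf of geometric origin on $U/T$. Then $H_T(U,\cP)=H(U/T,\bar\cP[1])$, and $\hbar$ acts as a nonzero multiple of a $p$-ample class.

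Let $M^-$ be the image of $H_{Z^-\setminus0,T}(U,\cP)$ in $H_T(U,\cP)$. Since $Z/\!/T$ contracts to $0$, this is the image of the costalk of $p_*\bar\cP[1]$ at $0$ in its stalk. By the decomposition theorem, $M^-$ is the multiplicity space of the skyscraper sheaf at $0$ in $p_*\bar\cP[1]$. Thus $\hbar$ satisfies hard Lefschetz on $M^-$, with center in degree $-1$. We claim that restriction to $U$ induces an isomorphism
\begin{equation}\label{e:M}
N^-/(N^+\cap N^-)\cong M^-.
\end{equation}
The module $H_{Z^-\setminus0,T}(U,\cP)$ is torsion and $H_{\{0\},T}(\cP)$ is free. So the connecting map between them vanishes, and $N^-\to M^-$ is onto. It kills $N^+\cap N^-$, because $Z^+\subseteq Z'$. Conversely, an element of its kernel lifts to a class supported in $Z'$. As $Z'\cap Z^-=\{0\}$, it pairs with $N^-(\D\cP)$ into $R$. By Proposition \ref{p:attr}, it lies in $N^+$. This proves \eqref{e:M}.

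Apply this argument to the inverse action of $T$. It identifies $N^+/(N^+\cap N^-)$ with the multiplicity space of the skyscraper in a proper direct image whose fiber over $0$ is $(Z^+\setminus0)/T$. By hypothesis, the vanishing cycles are zero along this fiber. Since $\phi_\Theta$ preserves the skyscraper, its multiplicity is zero. Hence $N^+\subseteq N^-$.

Choose a homogeneous basis $(n_k)$ of $N^+$ and integers $j_k\ge0$ such that $(\hbar^{-j_k}n_k)$ is a basis of $N^-$. If $j_k>0$, the corresponding cyclic summand of $M^-$ occupies the degrees from $\deg n_k-2j_k$ to $\deg n_k-2$. Hard Lefschetz gives $\deg n_k=j_k$.

To treat $j_k=0$, note that $H_T(\cP)$ is the equivariant stalk of $\cP$ at $0$, and that $Z^+\subseteq\Theta^{-1}(0)$. So the map defining $N^+$ factors through
$$H_{Z^+,T}(\phi_\Theta\cP)=H_{\{0\},T}(\phi_\Theta\cP).$$
This vanishes in negative degrees, by perversity. Thus $N^+$ lies in nonnegative degrees, and so does $N^+(\D\cP)$. By duality, a homogeneous basis of $N^-$ has nonpositive degrees. Hence $j_k=0$ forces $\deg n_k=0$.

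Finally, if the support is contained in $\{0\}$, the hypothesis also holds for the inverse action. Then $N^-\subseteq N^+$, and all $j_k$ vanish.
\end{proof}

\subsection{Factorization of the direct image}
The direct sum maps $Z_v(u)\times Z_w(0)\to Z_{v+w}(u)$ are finite (see \cite{MR}). We denote by $\circledast$ the direct image of the external product. Let $\iota_0:Z_w(0)\to Z_w(u)$ be the closed embedding given by zero framing maps. Let $\cQ_w(u)$ be the sum of the shifted simple summands of $\cK_w(u)$ which are supported in $Z_w(0)$. It is self-dual.

Let $S_v(u)\subseteq Z_v(u)$ be the smooth open set of simple representations. Let $\IC_v(u)$ be the intersection complex of its closure, or zero if $S_v(u)$ is empty. Define $u(v)$ by
$$u(v)^+\cdot w=u^+\cdot w-\chi(v,w),\qquad u(v)^-\cdot w=u^-\cdot w-\chi(w,v).$$
If $S_v(u)$ is nonempty, then $u(v)$ is a framing. Indeed, its entries are the dimensions of the extension groups between a point of $S_v(u)$ and the simple representations at the vertices of $\Gamma$. Note that $u(v)(v')=u(v+v')$.

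\begin{prop}\label{p:dec}\hfill
\begin{enumerate}
\item The complex $\cQ_w(u)$ depends on $u$ only through $u^+-u^-$.
\item $\cK_v(u)\cong\bigoplus_{v'+w=v}\IC_{v'}(u)\circledast\cQ_w(u(v'))$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The perverse cohomology of $\cQ_w(u)$ is the image of the map induced on perverse cohomology by $\iota_0^!\cK_w\to\iota_0^*\cK_w$. The variety $X_w(u)$ is a vector bundle over $H=X_w(u^+,0)=\pi^{-1}(Z_w(0))$. So this map is multiplication by the Euler class of that bundle on $\pi_*\C_H$.

Add one arrow $\infty\to x$ and one arrow $x\to\infty$, and let $H'$ be the new variety $H$. Then $H\subseteq H'$ is the zero locus of the new framing vector. The new Euler class has one more factor, which is the class of $H$ up to sign. Hence the new map is, up to sign, restriction to $H$, followed by the old map, followed by the Gysin map. The open subset of $H'$ where the old framing vectors generate is a vector bundle over $H$. Restriction to an open subset of a smooth variety is onto the lowest weight part of each perverse direct image, and $\pi_*\C_H$ is pure. So the restriction is surjective on perverse cohomology. Dually, the Gysin map is injective. The image is therefore unchanged.

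(b) We compute in the Grothendieck groups of mixed Hodge modules \cite{Sa}. Adjoin a square root of the Lefschetz class $\LL$, and normalize $\cK$, $\cQ$ and $\IC$ to be self-dual of weight zero. For a variety or stack over $Z_v$, brackets denote the direct image with compact supports of the constant sheaf. For stacks we invert the elements $\LL^k-1$, which are not zero divisors.

The quotient of $M\in X_{v'+w}(u)$ by its largest subrepresentation vanishing at $\infty$ is simple. Let $X_{v',w}$ be the stratum where this quotient has dimension vector $v'$, and let $\mathfrak M_w$ be the stack of unframed representations. Consider the stack of all extensions $0\to M'\to M\to M''\to0$ with $M'\in\mathfrak M_w$ and $M''\in S_{v'}(u)$. Stratify it by the dimension vector of the subrepresentation $M_1$ generated at $\infty$. Given $M_1$, the representation $M$ is recovered as a pushout from an arbitrary extension of $M/M_1$ by $M_1\cap M'$. Hence
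$$\LL^{u(v')^+\cdot w}\,[S_{v'}(u)]\circledast[\mathfrak M_w]=\sum_{w'+w''=w}\LL^{-\chi(w'',w')}[X_{v',w'}]\circledast[\mathfrak M_{w''}].$$
This recursion determines $[X_{v',w}]$. Comparing it with the recursion for the framing $u(v')$ and the dimension vector $0$, we get $[X_{v',w}]=[S_{v'}(u)]\circledast[X_w(u(v')^+,0)]$. Also, $\dim X_{v'+w}(u)=\dim S_{v'}(u)+\dim X_w(u(v'))$. Setting $s_{v'}=\LL^{-\dim S_{v'}(u)/2}[S_{v'}(u)]$, we obtain
\begin{equation}\label{e:strat}
\cK_v(u)=\sum_{v'+w=v}s_{v'}\circledast\iota_0^*\cK_w(u(v')).
\end{equation}

We now use induction on the total dimension of $v$, for all framings at once. Restrict \eqref{e:strat} to the complement $Z^\circ$ of $Z_v(0)$. The term $v'=0$ disappears, and the induction hypothesis applies to the other terms. So on $Z^\circ$ we have
$$\cK_v(u)=\sum_{\substack{v'+w=v\\ v'\ne0}}C_{v'}\circledast\cQ_w(u(v')),\qquad
C_{v'}=\sum_{\substack{v_1+v_2=v'\\ v_1\ne0}}s_{v_1}\circledast\iota_0^*\IC_{v_2}(u(v_1)).$$
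The same identity holds for all smaller dimension vectors. Since $\cK$ and $\cQ$ are self-dual and $\cQ_0$ is the unit, it follows recursively that $C_{v'}$ is self-dual away from $Z_{v'}(0)$.

On the other hand, $s_{v'}-\IC_{v'}(u)$ is a combination of pure modules of negative weight. So is $\iota_0^*\IC_{v_2}$ for $v_2\ne0$, as this complex has weights $\le0$ and lies in negative perverse degrees. Thus $C_{v'}-\IC_{v'}(u)$ has only negative weights. Duality reverses weights, so this difference vanishes away from $Z_{v'}(0)$.

The two sides of (b) are therefore pure complexes with the same class on $Z^\circ$. Hence they have the same summands not supported in $Z_v(0)$. On the right, the summands supported in $Z_v(0)$ are exactly those of the term $v'=0$, and these agree with the left side by definition.
\end{proof}

Since $T$ is connected, (b) also holds equivariantly. The preimage of $Z^\pm$ under the direct sum map is $Z^\pm\times Z^\pm$. The K\"unneth formula gives a single isomorphism under which, for both signs,
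\begin{equation}\label{e:kunneth}
N_v^\pm\cong\bigoplus_{v'+w=v}N^\pm(\IC_{v'}(u))\otimes_RN^\pm(\cQ_w(u(v'))).
\end{equation}

\section{Gradings on Weyl Modules}\label{s:grading}

From now on $\Gamma=\Gamma_\xi$, and $u_m$ is the framing attached to $m$ in Definition \ref{d:quiver}. The formula for $A_{i,a}$ gives
\begin{equation}\label{e:shift}
u_m(v)^+-u_m(v)^-=u^+_{mA^{-v}}-u^-_{mA^{-v}}.
\end{equation}
In this section $m$ is dominant and the framing is $u=u_m$.

\subsection{The shuffle realization}
For $\beta=\sum n_i\alpha_i$, let $\cO_\beta$ be the ring of Laurent polynomials over $\A$ in $n_i$ variables of color $i$ for each $i$, symmetric in each color. For variables $z,z'$ of colors $i,j$, put
$$\zeta(z,z')=\begin{cases}(z-q_i^2z')/(z-z')&\text{if }i=j,\\ \sgn(i-j)\,(z-q^{b_{ij}}z')&\text{if }c_{ij}<0,\\ 1&\text{otherwise.}\end{cases}$$
The shuffle product is $F*G=\Sym\big(F(z)G(z')\prod\zeta(z_a,z'_b)\big)$. We assign to $x_{i,r}^-$ the monomial $z^r\in\cO_{\alpha_i}$, and to a word in these generators the corresponding product. Ordered monomials in the divided powers of one color give Hall--Littlewood polynomials up to powers of $q$, and these span $\cO_{n\alpha_i}$ \cite[III.2]{Mac}. So the $\A$-span $\cS$ of all monomials in divided powers is the algebra generated by the $\cO_{n\alpha_i}$. Each component $\cS_\beta$ is an ideal of $\cO_\beta$.

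The next lemma is essentially in \cite[\S2]{Ne}.

\begin{lem}\label{l:shuffle}
This assignment induces a surjection $\cS_\beta\to\W_{\lambda-\beta}$, written $F\mapsto F\one$. If $G=\Sym\big(g\prod_{a<b}\zeta(z_b,z_a)\big)$, where $z_a$ has color $i_a$, then
\begin{equation}\label{e:form}
\langle G\one,F\one\rangle=\Res_{z_1}\cdots\Res_{z_n}\frac{gF}{\prod_{a<b}\zeta(z_a,z_b)}\prod_a\frac{\Psi_{i_a}(z_a)}{(q_{i_a}-q_{i_a}^{-1})z_a},
\end{equation}
where $\Res$ is the sum of the residues away from $0$ and $\infty$. The ring $\cO_\beta$ acts on $\W_{\lambda-\beta}$ by self-adjoint operators, and $U_\A^0$ acts through $\cO_\beta$.
\end{lem}

\begin{proof}
On the sum of the spaces $\C(q)\otimes\cO_\beta$, let $x^-_{i,r}$ act by left multiplication by $z^r$. Let $\psi_i^\pm(z)$ act by the expansions of $\Psi_i(z)\prod_a\zeta(z,z_a)/\zeta(z_a,z)$, and put
$$x^+_{i,r}F=\frac1{q_i-q_i^{-1}}\Res_z\frac{z^{r-1}\Psi_i(z)F(z,z_1,z_2,\dots)}{\prod_a\zeta(z_a,z)}.$$
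These operators satisfy \eqref{e:rel}. Indeed, in $x^+_{i,r}x^-_{j,s}F$ the term in which $z$ is the newly inserted variable gives the commutator, and the other terms give $x^-_{j,s}x^+_{i,r}F$. The relations \eqref{e:rel} suffice to evaluate the form on any two words applied to $\one$. This proves \eqref{e:form}. Since the form is nondegenerate, $F\one$ depends only on $F$. In \eqref{e:form}, a symmetric polynomial can be moved from $F$ to $G$, which gives the action of $\cO_\beta$. The formula for $\psi_i^\pm(z)$ says that $U^0_\A$ acts by the $\ell$-weight $m\prod_aA^{-1}_{i_a,z_a}$, formed with the parameter $q$. Its values lie in $\cO_\beta$.
\end{proof}

\subsection{The Weyl lattice is the attracting lattice}
Fix $\xi$ and put $q=\xi e^\hbar$. The maximal ideals of the rings $\cO_\beta$ lying over $q=\xi$ are the dimension vectors $v$ of $\Gamma_\xi$. Accordingly, there is an orthogonal decomposition
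$$\W\otimes_\A\C[[\hbar]]=\bigoplus_v\widehat\W_v,$$
and $\widehat\W_v/\hbar$ has $\ell$-weight $mA^{-v}$. Substitute $z=ae^y$ for a variable near the vertex $(i,a)$. The completed local ring at $v$ becomes the completion $\widehat\cO_v$ of the graded ring $\cO_v$ of polynomials in $\hbar$ and the $y$'s which are symmetric at each vertex. By Definition \ref{d:quiver}, the following hold up to units:
\begin{equation}\label{e:units}
\zeta(z,z')\sim\eta(y,y'),\qquad\prod_a\Psi_{i_a}(z_a)\sim\e_v^-/\e_v^+,\qquad\prod_a(q_{i_a}-q_{i_a}^{-1})\sim\e_v^0.
\end{equation}
Hence $\widehat\cS_v=\cS_\beta\widehat\cO_v$ is the completion of the homogeneous ideal $\cS_v\subseteq\cO_v$ spanned by the elements $\Sym\big(g\prod_{a\prec b}\eta(y_b,y_a)\big)$ in which each block has a single color. Let $\W_v$ be the image of $\e_v^-\cS_v$ in $H_T(X_v)$.

\begin{lem}\label{l:local}
The module $\W_v$ is a sublattice of full rank in $N_v^+$. The rule $F\one\mapsto\e_v^-F$ identifies $\widehat\W_v$ with the completion of $\W_v$. Under this identification $\langle x,x'\rangle=(x,\theta_vx')$ for a unit $\theta_v\in\widehat\cO_v$.
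\end{lem}

\begin{proof}
All oriented cycles of a single color have positive weight. So a flag variety with blocks of a single color maps into $X_v^+$, and $\W_v\subseteq N_v^+$ by \eqref{e:push}. The ranks agree by Lemma \ref{l:nil}.

Both \eqref{e:form} and \eqref{e:tower} are Grothendieck residues for a triangular system of monic polynomials. In particular, \eqref{e:form} is a sum of local terms, which may be computed in the coordinates $y$. Write $\zeta=\theta\eta$. Then $G$ is given by the polynomial $g'=g\prod_{a<b}\theta(y_b,y_a)$ and the kernel $\eta$. By \eqref{e:units}, the local integrand is
$$\frac{\theta_v\,g'F\,\e_v^-}{\e_v^0\,\e_v^+\prod_{a<b}\eta(y_a,y_b)},$$
where $\theta_v$ is $\prod_{a\ne b}\theta(y_a,y_b)^{-1}$ times a symmetric unit. By \eqref{e:push} and \eqref{e:tower}, its residue is $(\e_v^-G,\theta_v\e_v^-F)$. The elements $G$ coming from complete flags span $\widehat\cS_v[\hbar^{-1}]$, so this identity holds for all $G$. Both forms are nondegenerate. Hence $F\mapsto F\one$ and $F\mapsto\e_v^-F$ have the same kernel.
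\end{proof}

\begin{thm}\label{t:lattice}
For all $\xi$, $m$ and $v$, we have $\W_v=N_v^+$.
\end{thm}

\begin{proof}
Fix $m$ and $\mu=\lambda-\beta$, and let $\xi$ vary. Label the vertex $((i,a\xi^k),k)$ of the covering quiver by $(i,a,k)$. With this labeling, the framed covering quiver does not depend on $\xi$, and its dimension vectors are the configurations of \S\ref{ss:alg}. Thus the $h_\nu$ do not depend on $\xi$. By Lemma \ref{l:local} and Proposition \ref{p:attr}, we have $\sum_\nu h_\nu(1)=\dim V_q(m)_\mu$ and
\begin{equation}\label{e:disc}
\ord_{q=\xi}D_\mu=\sum_\nu h_\nu(1)\sigma_\xi(\nu)+2\sum_v\dim_\C N_v^+/\W_v.
\end{equation}
Here $\nu$ and $v$ run over the configurations and dimension vectors whose colors add up to $\beta$.

We sum $\sigma_\xi(\nu)$ over $\xi$. Two particles $(j,a,k)$ and $(i,a',k')$ with $c_{ij}\ne0$ contribute to \eqref{e:sigma} exactly when $a'\xi^n=a$, where $n=k'-k+b_{ij}$. If $n\ne0$, this happens for $|n|$ values of $\xi$. So their total contribution is $-n$, and this is also true for $n=0$. In the same way, a factor $Y_{i,a}$ of $m$ and a particle $(i,a',k')$ contribute $-(k'-d_i)$ through one framing arrow and $-(-k'-d_i)$ through the other. The heights cancel in the total, and
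$$\sum_{\xi\in\C^\times}\sigma_\xi(\nu)=2(\lambda,\beta)-(\beta,\beta)=(\lambda,\lambda)-(\mu,\mu).$$
Summed over $\xi$, the first term on the right of \eqref{e:disc} therefore already attains the bound of Proposition \ref{p:bound}. The second term must vanish for every $\xi$.
\end{proof}

\subsection{Graded composition series}
The Weyl module $W_\xi(m)=\bigoplus_v\W_v/\hbar$ is now graded. Since $\theta_v$ is a unit, the Jantzen filtration can be computed with the homogeneous form $(\ ,\ )$. So its layers, and in particular $V_\xi(m)$, are graded. For a graded subquotient $M$, put
$$\gch M=m\sum_{v,j}\dim M_v^j\;t^jA^{-v}.$$
If $F\in\cS_v$ has degree $k$ as a polynomial, then
\begin{equation}\label{e:deg}
\deg F\one=2k+\chi(v,v)+(u^--u^+)\cdot v.
\end{equation}

Let $J$ be either $I$ or a single node $\{i\}$. Let $U_J$ be the corresponding specialized quantum loop algebra, which has parameter $\xi^{d_i}$ in the second case. Suppose the part $m'_J$ of a Laurent monomial $m'$ with colors in $J$ is dominant. The graded character of the simple $U_J$-module with highest $\ell$-weight $m'_J$ is $m'_J$ times a polynomial in the $A^{-1}_{i,a}$ with $i\in J$. Let $\chi_J(m')$ be $m'$ times this polynomial, with the $A_{i,a}$ now read in the variables of $\g$.

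\begin{lem}\label{l:JH}
The element $\gch W_\xi(m)$ is an $\N[t^{\pm1}]$-linear combination of elements $\chi_J(m')$ with $m'\le m$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the algebra of endomorphisms of $W_\xi(m)$ generated by $U_J$ and the rings $\widehat\cO_v$, each acting on its own summand. It is generated by these rings, the left shuffle multiplications by $\cO_{n\alpha_i}$ for $i\in J$, and their adjoints. The units in \eqref{e:units} and Lemma \ref{l:local} can be absorbed into these rings. So $\mathcal A$ is unchanged if we replace $\zeta$ by $\eta$ and $\langle\ ,\ \rangle$ by $(\ ,\ )$. Hence $\mathcal A$ is graded, and $W_\xi(m)$ has a composition series of graded $\mathcal A$-modules.

Let $M$ be a composition factor. Choose $v'$ of minimal total dimension with $M_{v'}\ne0$, and a nonzero homogeneous $x\in M_{v'}$ killed by the maximal ideal of $\widehat\cO_{v'}$. Then $x$ is a highest-$\ell$-weight vector for $U_J$, of $\ell$-weight $m'=mA^{-v'}$. If a symmetric polynomial $p$ becomes $\sum p'\otimes p''$ when its variables are split into two groups, then
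$$p\,(F*G)=\sum(p'F)*(p''G).$$
This identity shows that $U_Jx$ is $\mathcal A$-stable. Its adjoint shows the same for the maximal proper $U_J$-submodule of $U_Jx$. So $M$ is the simple $U_J$-module of highest $\ell$-weight $m'_J$, which must be dominant.

Consequently the surjection $\widehat\cS_w\to M_{v'+w}$, $F\mapsto F*x$, has the same kernel as the one used to grade that simple module. Since the maximal ideal kills $x$, replacing $\zeta$ by $\eta$ in $F*x$ only multiplies $F$ by a unit. This leaves the kernel unchanged and makes the map homogeneous. By \eqref{e:shift} and \eqref{e:deg}, its degree is $\deg x$. Thus $\gch M=t^{\deg x}\chi_J(m')$.
\end{proof}

\begin{thm}\label{t:gch}
We have $\gch W_\xi(m)=E_t(m)$.
\end{thm}

\begin{proof}
By Theorem \ref{t:lattice} and Proposition \ref{p:attr}, $\gch W_\xi(m)$ is given by \eqref{e:E} with $h_\nu$ in place of $f_\nu$. The parts of the covering quiver with different middle entries $a$ are joined only through $\infty$. So $X_\nu$ is a product over $a$, and $h_\nu=\prod_ah_{\lambda_a,\nu_a}$. It remains to prove $h_{\lambda,\nu}=f_{\lambda,\nu}$. For this we take $\xi$ of infinite order and let all parameters of $m$ be equal to $1$. Then $\sigma_\xi(\nu)=0$, and the claim becomes $\gch W_\xi(m)=F_t(m)$.

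First let $\g=\mathfrak{sl}_2$ and $\lambda=n\omega_1$. The q-character of $W_\xi(m)$ shows that $h_\nu=0$ unless $\nu$ consists of $k$ particles of height $1$, for some $k$. In that case $X_\nu$ is the Grassmannian of $k$-dimensional quotients of $\C^n$. So $h_\nu$ is the symmetric $t$-binomial coefficient, and so is $f_\nu$. This proves the theorem for $\mathfrak{sl}_2$.

By Lemma \ref{l:JH} and unitriangularity, the graded characters of the simple modules for $\mathfrak{sl}_2$ are therefore $\Z[t^{\pm1}]$-combinations of the $E_t$. As $\xi$ has infinite order, the latter are normalized ordered products of elements $Y(1+A^{-1})$. For general $\g$ it follows that $\chi_{\{i\}}(m')\in\mathfrak K_i$. Lemma \ref{l:JH} now gives $\gch W_\xi(m)\in\bigcap_i\mathfrak K_i$. This element has nonnegative coefficients, and at $t=1$ its only dominant monomial is $m$ (see \S\ref{ss:weyl}). By Theorem \ref{t:F} it equals $F_t(m)$.
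\end{proof}

\section{Characters of Simple Modules}\label{s:proof}

\subsection{The potential}
Let $m$ be any Laurent monomial. In a representation of $\Gamma_\xi(m)$, let $M_i$ be the sum of the spaces of color $i$. The arrows assemble into maps $\varepsilon_i:M_i\to M_i$, and maps $\alpha_{ij}:M_j\to M_i$ for $c_{ij}<0$. Each factor $s$ of $m$, of color $i_s$, gives maps $\mathsf a_s:\C\to M_{i_s}$ and $\mathsf b_s:M_{i_s}\to\C$. Define functions on $Z_v(u_m)$ by
$$\Theta_0=\sum_{c_{ij}<0}\sgn(i-j)\tr\big(\varepsilon_i^{-c_{ij}}\alpha_{ij}\alpha_{ji}\big),\qquad
\Theta=\Theta_0+\sum_s\mathsf b_s\varepsilon_{i_s}^{k_s}\mathsf a_s.$$
Here $k_s=1$ for a factor $Y$. For a factor $Y^{-1}$ we take $k_s=2l-1$ if $\xi$ has finite order $l$, and we omit the term otherwise. All terms are sums of traces of oriented cycles. The function $\Theta_0$ is $T$-invariant, and so is $\Theta$ if $m$ is dominant.

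\begin{lem}\label{l:crit}
Let $\Sigma\subseteq Z_v(u_m)$ be the image of the critical locus of $\Theta\circ\pi$.
\begin{enumerate}
\item If $m$ is dominant, then $\Sigma\subseteq Z_v^-$.
\item For any $m$, we have $\Sigma\cap Z_v(0)\subseteq\{0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
A critical point satisfies $\varepsilon_{i_s}^{k_s}\mathsf a_s=0$ and $\mathsf b_s\varepsilon_{i_s}^{k_s}=0$ for each term that is present, as well as
\begin{gather}\label{e:comm}
\varepsilon_i^{-c_{ij}}\alpha_{ij}=\alpha_{ij}\varepsilon_j^{-c_{ji}},\\ \label{e:mesh}
\sum_{j:\,c_{ij}<0}\sgn(i-j)\sum_{k=0}^{-c_{ij}-1}\varepsilon_i^k\alpha_{ij}\alpha_{ji}\varepsilon_i^{-c_{ij}-1-k}+\sum_{s:\,i_s=i}\ \sum_{k=0}^{k_s-1}\varepsilon_i^k\mathsf a_s\mathsf b_s\varepsilon_i^{k_s-1-k}=0.
\end{gather}
By \eqref{e:comm}, the operator $\varepsilon=\bigoplus_i\varepsilon_i^{r^\vee/d_i}$ commutes with all $\alpha_{ij}$.

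(a) The $\mathsf a_s$ generate the representation, so $\varepsilon=0$. It suffices to show that an oriented cycle with nonzero trace has negative weight. The only arrows of positive weight are the $\varepsilon_i$, and $\varepsilon_i=0$ if $d_i=r^\vee$. So we may assume $r^\vee>1$.

Consider a maximal stretch of the cycle through vertices with $d_i=1$. By \eqref{e:comm}, the arrows $\varepsilon_i$ can be moved freely along it. If the stretch is the whole cycle, one such arrow makes the product nilpotent. If the stretch is adjacent to $\infty$, one such arrow makes the product zero. Any other stretch contains at most $r^\vee-1$ of these arrows, each of weight $2$. It is entered and left through arrows of weight $-r^\vee$, which are adjacent to no other stretch. Hence the total weight is negative.

(b) A point of $X_v$ over $Z_v(0)$ has all $\mathsf b_s=0$. The operator $\varepsilon$ is nilpotent. For $\xi$ of finite order this holds because a power of $\varepsilon$ kills the generators, and for $\xi$ of infinite order it is automatic. Equations \eqref{e:comm} and \eqref{e:mesh} then make the representation a module over a generalized preprojective algebra of Dynkin type. This algebra is finite-dimensional \cite[Corollary 12.7]{GLS}. It is positively graded by $\deg\varepsilon_i=2d_i$ and $\deg\alpha_{ij}=b_{ij}+4$. So all sufficiently long paths act by zero, and the point lies over $0$.
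\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:end}
For a Laurent monomial $m'$, define
$$B(m')=m'\sum_w\grk N^+(\cQ_w(u_{m'}))\,A^{-w}.$$
This series has leading term $m'$ and finitely many terms of each weight. So the $B(m')$ are linearly independent over $\Z[t^{\pm1}]$, even for infinite sums whose weights are bounded above and which are finite in each weight.

Write $\cQ_w(u_{m'})=\bigoplus_j\cP_j[-j]$ with $\cP_j$ perverse. These sheaves are supported in $Z_w(0)$, where $\Theta=\Theta_0$. Since $\phi_\Theta\cK_w$ is supported in $\Sigma$, Lemma \ref{l:crit}(b) shows that $\phi_{\Theta_0}\cP_j$ is supported in $\{0\}$. By Proposition \ref{p:lefschetz}, the lattices $N^+(\cP_j)$ and $N^-(\cP_j)$ coincide and are generated in degree zero. Relative hard Lefschetz gives $\cP_j\cong\cP_{-j}$. Hence
\begin{equation}\label{e:B}
N^+(\cQ_w(u_{m'}))=N^-(\cQ_w(u_{m'})),\qquad B(m')\text{ is invariant under }t\mapsto t^{-1}.
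\end{equation}

Now let $m$ be dominant. By Lemma \ref{l:crit}(a), Proposition \ref{p:lefschetz} applies to the summands $\IC_{v'}(u_m)$. Let $n_{v',j}$ be the number of basis vectors of degree $j$ in $N^+(\IC_{v'}(u_m))$; it is zero for $j<0$. By Theorem \ref{t:lattice} and Proposition \ref{p:attr}, the lattice $\W_v$ is $N_v^+$ and its dual is $N_v^-$. So the $v$-component of $W_\xi(m)^j$ is the image of $N_v^+\cap\hbar^jN_v^-$.

We compute this with \eqref{e:kunneth}. By Proposition \ref{p:dec}(a) and \eqref{e:shift}, the second tensor factors there are those of \eqref{e:B} for $m'=mA^{-v'}$. By Proposition \ref{p:lefschetz}, a basis vector of degree $j$ in a first factor contributes exactly to the $j$-th layer. Therefore
\begin{equation}\label{e:layers}
\gch\big(W_\xi(m)^j/W_\xi(m)^{j+1}\big)=t^jC_j(m),\qquad C_j(m)=\sum_{v'}n_{v',j}\,B(mA^{-v'}).
\end{equation}
Define $L_t(m)=\gch V_\xi(m)=C_0(m)$. By \eqref{e:B} it is invariant under $t\mapsto t^{-1}$, and it clearly satisfies (a). Theorem \ref{t:gch} and Lemma \ref{l:JH} with $J=I$ give
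$$\sum_{j\ge0}t^jC_j(m)=E_t(m)=L_t(m)+\sum_{m'<m}P_{m,m'}(t)L_t(m'),$$
for some $P_{m,m'}=\sum_jp_{m',j}t^j\in\N[t^{\pm1}]$.

When expanded in the series $B$, all the $C_j(m)$ and $L_t(m')$ have coefficients which do not involve $t$. We may thus compare powers of $t$. For $j\le0$ we get $\sum_{m'}p_{m',j}L_t(m')=0$. So $P_{m,m'}\in t\N[t]$, and \eqref{e:KL} holds. For $j>0$ we get $C_j(m)=\sum_{m'}p_{m',j}L_t(m')$. Setting $t=1$ and using \eqref{e:layers} proves (b).\hfill\qedsymbol

\subsection{Fundamental modules}
Theorem \ref{t:main} determines in particular the q-characters of the fundamental modules at all roots of unity, a problem taken up in \cite[\S6.3]{JM}. We close with an exceptional case.

\begin{ex}
Let $\g$ be of type $G_2$, with $d_1=1$ and $d_2=3$. We write $Y_{i,k}$ for $Y_{i,\xi^k}$ and take $m=Y_{2,0}$. The module $W_\xi(m)$ has dimension $15$, and all coefficients of $F_t(m)$ are equal to $1$. Apart from $m$, the monomials of dominant weight are
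$$Y_{1,1}Y_{1,3}Y_{1,7}^{-1},\qquad Y_{1,1}Y_{1,11}^{-1},\qquad Y_{2,4}Y_{2,8}^{-1},\qquad Y_{1,3}^{-1}Y_{1,9}Y_{2,2}Y_{2,10}^{-1}.$$
Suppose $\xi^4\ne1$ and $\xi^6\ne1$. Then only the second of these can be dominant, and this happens exactly when $\xi^{10}=1$. Its configuration $\nu$ has particles of color $2$ at heights $3,7$ and of color $1$ at heights $4,6,10$. Put $\delta_k=1$ if $\xi^k=1$ and $\delta_k=0$ otherwise. Formula \eqref{e:sigma} gives
$$\sigma_\xi(\nu)=-\delta_2+\delta_6-\delta_8+\delta_{10}.$$
If $\xi$ has order $5$ or $10$, the constant term of $E_t(m)$ is therefore $t$, and $E_t(m)=L_t(m)+t$. So $V_\xi(m)$ has dimension $14$, the submodule $W_\xi(m)^1$ is the trivial module, and $W_\xi(m)^2=0$. For all other $\xi$ under consideration, $W_\xi(m)$ is simple.
\end{ex}

\end{document}
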